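\documentclass[reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand*{\Re}{\operatorname{Re}}
\renewcommand*{\Im}{\operatorname{Im}}
\newcommand*{\diam}{\operatorname{diam}}
\newcommand*{\osc}{\operatorname{osc}}
\newcommand*{\capa}{\operatorname{cap}}
\newcommand*{\pv}{\operatorname{p.v.}}
\newcommand*{\RR}{\mathbb R}
\newcommand*{\CC}{\mathbb C}
\newcommand*{\HH}{\mathbb H}
\newcommand*{\barH}{\overline\HH}
\newcommand*{\cL}{\mathcal L}

\title{Real-variable characterisations of the driving functions of Loewner traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

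\begin{document}
\maketitle

\begin{abstract}
It has been an open problem to say which driving functions of the chordal Loewner equation generate a continuous trace. We give necessary and sufficient conditions that involve only the Loewner equation on the real line. For driving functions no rougher than Brownian motion we prove two of them: 1. The trace exists if and only if the real equation has a first integral of prescribed total mass. For simple traces this is a linear Abel equation, and its solution is the trace. 2. The trace exists if and only if every time has zero capacity, for a capacity defined by the real flow. The second criterion has a version for all continuous driving functions, and the capacity determines the modulus of continuity of the trace up to powers. As an application we obtain an explicit pathwise test which Brownian motion passes for $\kappa<4$ and which also covers anticipating time changes.
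\end{abstract}

\section{Introduction and main results}

Every continuous function $\xi\colon[0,T]\to\RR$ drives a growing family of hulls in the upper half-plane $\HH$, but these hulls need not come from a curve. Y. Yuan \cite{Yua20} has characterised the curves that occur as traces, and pointed out that the driving functions of traces have not been characterised. For simple traces this question goes back to L\"owner \cite[Section 5]{Low23}. The recent paper \cite{PS26}, which gives criteria in terms of the topology of the hulls, still records it as open.

Several sufficient conditions are known. A simple trace exists if the $1/2$-H\"older norm of $\xi$ is less than $4$ \cite{MR05,Lin05}, and for certain functions of finite variation \cite{FS17,STW19}. Multiples $\sqrt\kappa B$ of Brownian motion generate traces almost surely \cite{RS05,LSW04}, but the proofs are of a different kind, and \cite{STW19} asks which property of the sample paths is responsible. On the other hand, the spirals of \cite{MR05,LMR10} have $1/2$-H\"older driving functions and no trace. It can even happen that $\xi$ generates a trace and a smaller multiple of $\xi$ does not \cite{LMR10}. So no upper bound on the increments of $\xi$ can be a characterisation.

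We answer the question in terms of the \emph{real Loewner equation}
\begin{equation}\label{eq:real}
\dot x(t)=\frac{2}{x(t)-\xi(t)},\qquad x(t)\in\RR .
\end{equation}
A \emph{solution} may be defined on any time interval, and does not touch the graph of $\xi$ there. We call a locally bounded function $u\colon[0,T]\times\RR\to\CC$ a \emph{first integral} if
\begin{enumerate}[label=(\alph*)]
\item $u$ is constant along every solution of \eqref{eq:real},
\item\label{it:right} $u(t',x')\to u(t,x)$ whenever $(t',x')\to(t,x)$ with $t'\ge t$,
\item\label{it:tip} $t\mapsto u(t,\xi(t))$ is continuous.
\end{enumerate}
We write $u_t=u(t,\cdot)$. If $u$ has compact support, its \emph{mass} is $A(t)=\int_\RR u_t\,dx$.

We say that $\xi$ has \emph{finite quadratic oscillation} if $\sum_{I\in\pi_n}(\osc_I\xi)^2$ stays bounded along some sequence of partitions $\pi_n$ of $[0,T]$ with mesh tending to $0$. This holds for $1/2$-H\"older functions and for functions of finite variation. By Doob's inequality and Fatou's lemma, it holds almost surely for every continuous semimartingale. So it covers SLE$_\kappa$ for all $\kappa$, and all the other examples above.

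Our main result is the following.

\begin{theorem}\label{th:main}
Let $\xi\in C([0,T];\RR)$ have finite quadratic oscillation. Then the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item\label{it:trace} $\xi$ generates a continuous trace $\gamma$.
\item\label{it:mass} There is a first integral $F$ with $F(0,x)=x$ and
\[ \lim_{R\to\infty}\int_{-R}^R F(t,x)\,dx=2\pi i t\qquad\text{for all }t\in[0,T]. \]
\item\label{it:wiener} For every $t\in{]0,T]}$ and $\varepsilon>0$ there is a real, compactly supported first integral $u$ with mass $A\in W^{1,2}[0,T]$ such that
\[ u(t,\xi(t))=1\qquad\text{and}\qquad \|u_0\|^2_{H^{1/2}(\RR)}+\int_0^tA'(r)^2\,dr<\varepsilon . \]
\end{enumerate}
In this case $F$ is unique, and $\gamma(t)=F(t,\xi(t))$.
\end{theorem}

If the trace exists, the boundary values of the inverse Loewner maps satisfy \ref{it:mass}. The point is the converse. We do not assume that $F(t,\cdot)$ has a holomorphic extension, and one scalar identity for each $t$ turns out to force it. Property \ref{it:wiener} is a criterion of Wiener type. It is verified by exhibiting test functions, one time $t$ after the other, and it asks for no uniformity in $t$.

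\begin{remark}
Continuity in \ref{it:right} has to be one-sided, since $F$ jumps when the trace closes a bubble. If \ref{it:tip} is dropped, our proof shows that \ref{it:mass} characterises the chains whose domains all have locally connected boundary. By Belyaev's example (see \cite[Section 2.1]{Yua20}) this class is strictly larger.
\end{remark}

For rougher driving functions we need the higher moments of $u$ as well as its mass. Let
\[ \cL_r\varphi(x)=2\,\partial_x\frac{\varphi(x)-\varphi(\xi(r))}{x-\xi(r)} . \]
A compactly supported first integral $u$ has \emph{source} $h\in L^1[0,T]$ if
\begin{equation}\label{eq:source}
\int_\RR (u_t-u_0)\varphi\,dx=\int_0^t\!\int_\RR u_r\,\cL_r\varphi\,dx\,dr+\int_0^th(r)\varphi(\xi(r))\,dr
\end{equation}
for all $t$ and all polynomials $\varphi$. The case $\varphi=1$ says that $h=A'$. For a possibly degenerate interval $I=[a,b]\subseteq[0,T]$ we define
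\[ \capa(I)=\inf\Big\{\|u_0\|^2_{H^{1/2}(\RR)}+\int_0^bh^2\,dr\Big\}, \]
where $u$ ranges over the real, compactly supported first integrals that have a source $h\in L^2[0,T]$ and satisfy $u(t,\xi(t))\ge1$ for $t\in I$.

\begin{theorem}\label{th:general}
A function $\xi\in C([0,T];\RR)$ generates a continuous trace $\gamma$ if and only if $\capa(\{t\})=0$ for every $t\in{]0,T]}$. In this case, for every non-degenerate compact interval $I\subseteq[0,T]$,
\begin{equation}\label{eq:capdiam}
\frac1C\le\capa(I)\,\log\Big(2+\frac1{\diam\gamma(I)}\Big)\le C,
\end{equation}
where $C$ depends only on $T$ and $\|\xi\|_\infty$.
\end{theorem}

In particular, $\xi$ generates a H\"older continuous trace if and only if $\capa(I)\log(2+1/|I|)$ is bounded.

For simple traces the criteria become more concrete. We say that $\xi$ has \emph{no collisions} if no solution of \eqref{eq:real} reaches the graph of $\xi$ in forward time. Then two solutions $x^-(s,\cdot)<\xi<x^+(s,\cdot)$ issue from each point $(s,\xi(s))$. For $s<t$ we put
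\begin{gather*}
X^\pm(s,t)=|x^\pm(s,t)-\xi(t)|,\qquad L(s,t)=X^+(s,t)+X^-(s,t),\\
Q(s,t)=\partial_tL(s,t)=\frac2{X^+(s,t)}+\frac2{X^-(s,t)},
\end{gather*}
and $L=Q=0$ for $s\ge t$. For $U\in C[0,T]$ with $U(0)=0$ let
\[ A_U(t)=-\int_0^tU(s)\,d_sL(s,t). \]
When $\xi=0$ we have $L(s,t)=4\sqrt{t-s}$, and $U\mapsto A_U$ is Abel's integral operator.

\begin{corollary}\label{co:simple}
Let $\xi\in C([0,T];\RR)$ have finite quadratic oscillation and $\xi(0)=0$. Then $\xi$ generates a simple trace if and only if it has no collisions and the linear equation
\begin{equation}\label{eq:abel}
-\int_0^t\Gamma(s)\,d_sL(s,t)=2\pi it+\pv\int_\RR(g_t(x)-x)\,dx,\qquad t\in[0,T],
\end{equation}
has a continuous solution with $\Gamma(0)=0$. Here $g_t(x)$ is the solution of \eqref{eq:real} started from $x$ at time $0$. In this case $\Gamma$ is the trace.

The solvability of \eqref{eq:abel} can be replaced by the condition that for all $t\in{]0,T]}$
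\[ \inf\Big\{\int_0^t(A_U')^2\,dr\ \Big|\ U\in C([0,T];\RR),\ U(0)=0,\ U(t)=1,\ A_U\in W^{1,2}\Big\}=0 . \]
\end{corollary}

If there is only one singular time, as for a smooth spiral, no test functions are needed.

\begin{corollary}\label{co:alternative}
Let $\xi\in C([0,T];\RR)$ be locally Lipschitz on $[0,T[$. Then $\xi$ generates a simple trace if and only if it has no collisions and the equation
\begin{equation}\label{eq:adjoint}
\int_s^TQ(s,r)k(r)\,dr=1\qquad\text{for a.e. }s\in[0,T]
\end{equation}
has no solution $k\in L^2[0,T]$.
\end{corollary}

For $\xi=0$ the solution is $k(r)=(2\pi\sqrt{T-r})^{-1}$, which just fails to be square integrable.

Finally, we show that the criterion can be checked at Brownian regularity. Piecewise linear test functions lead to the scale-invariant quantity
\[ e(t,\delta)=\int_{t-2\delta}^t\Big(\frac1\delta\int_{t-2\delta}^{t-\delta}Q(s,r)\,ds\Big)^2dr . \]

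\begin{theorem}\label{th:test}
Suppose that $\xi\in C([0,T];\RR)$ has no collisions, that $\int_0^T(\int_0^rQ(s,r)\,ds)^2\,dr<\infty$, and that
\[ \liminf_{\delta\searrow0}e(t,\delta)<\infty\qquad\text{for every }t\in{]0,T]}. \]
Then $\xi$ generates a simple trace. So does $\xi\circ\sigma$ for every Lipschitz function $\sigma\colon[0,T']\to[0,T]$ with $\sigma(0)=0$ and $c\le\sigma'\le1$ for some $c>0$.
\end{theorem}

If the $1/2$-H\"older norm of $\xi$ is less than $4$, Lind's estimates for the real equation \cite{Lin05} show that $X^+$ and $X^-$ are comparable. Then $Q(s,r)\le C(r-s)^{-1/2}$, so $e$ is bounded and we recover the simple trace of \cite{MR05,Lin05}. Brownian motion passes the same test.

\begin{theorem}\label{th:brownian}
Let $B$ be a standard Brownian motion. For $\kappa\in{]0,4[}$, the function $\sqrt\kappa B$ almost surely satisfies the assumptions of Theorem~\ref{th:test}. Consequently, almost surely $B\circ\sigma$ generates a simple trace simultaneously for all Lipschitz functions $\sigma$ with $\sigma(0)=0$ and $0<\operatorname{ess\,inf}\sigma'\le\operatorname{ess\,sup}\sigma'<4$.
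\end{theorem}

Here $\sigma$ may depend on the whole path of $B$. The results on non-constant $\kappa$ in \cite{FS17,Yua21} require it to be adapted, and the simultaneous result of \cite{FTY21} concerns constant $\kappa<8/3$.

We do not know whether Theorem~\ref{th:main} holds without the assumption on the quadratic oscillation. Also, although Theorems~\ref{th:main} and~\ref{th:general} include self-intersecting and space-filling traces, our explicit test covers only simple ones.

Some of our tools come from earlier work. The real flow is studied in \cite{MR05,Lin05,MM24} in connection with conformal welding. Hadamard's variational formula underlies the coupling of SLE with the free field \cite{SS13}, and it is used in \cite{VW24} to disintegrate Dirichlet energy along a Loewner chain. Operators of the form $\cL_r$ generate the Markov processes attached to Loewner chains in \cite{FHS20}. Deducing continuity from infinitely many good scales is the idea of Lehto's condition, as used in \cite{AJKS11}.

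\section{Preliminaries and Outline}
\label{se:prelim}

We refer to \cite[Chapters 3 and 4]{Law05} for the basic theory. For $z\in\HH$, let $g_t(z)$ solve $\partial_tg_t(z)=2/(g_t(z)-\xi(t))$ with $g_0(z)=z$, up to its lifetime $T_z$. Then $g_t$ maps $H_t=\{z\in\HH\mid T_z>t\}$ conformally onto $\HH$. We write $f_t=g_t^{-1}$ and $f_{s,t}=g_s\circ f_t$ for $s\le t$. With $\rho(s,t)=\osc_{[s,t]}\xi+\sqrt{t-s}$, we have
\begin{equation}\label{eq:close}
\sup_{w\in\HH}|f_{s,t}(w)-w|\lesssim\rho(s,t).
\end{equation}
Here and below, $\lesssim$ denotes an inequality up to a constant factor. Near $\infty$ the map $f_t$ extends by reflection, and $f_t(w)=w-2t/w+O(|w|^{-2})$.

The function $\xi$ \emph{generates a continuous trace} $\gamma\in C([0,T];\barH)$ if $H_t$ is the unbounded component of $\HH\setminus\gamma[0,t]$ for every $t$. This holds if and only if $\gamma(t)=\lim_{y\searrow0}f_t(\xi(t)+iy)$ exists for all $t$ and is continuous, and then every $f_t$ extends continuously to $\barH$ (\cite[Theorem 4.1]{RS05}, \cite[Section 4.4]{Law05}). A trace is not constant on any interval. It is \emph{simple} if it is injective and $\gamma({]0,T]})\subseteq\HH$.

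Let $G(z,w)=\log\frac{|z-\bar w|}{|z-w|}$, and let
\[ P_r(z)=\frac{\Im g_r(z)}{|g_r(z)-\xi(r)|^2}\quad\text{for }r<T_z,\qquad P_r(z)=0\quad\text{otherwise}. \]
Put $G_t(z,w)=G(g_t(z),g_t(w))$ if $z,w\in H_t$, and $G_t(z,w)=0$ otherwise. Differentiating gives Hadamard's formula $\partial_tG_t(z,w)=-4P_t(z)P_t(w)$ for $t<T_z\wedge T_w$. Moreover, $\Im g_r(z)\to0$ as $r\nearrow T_z$. Hence, for $z\ne w$ in $\HH$,
\begin{equation}\label{eq:green}
4\int_0^tP_r(z)P_r(w)\,dr\le G(z,w)-G_t(z,w),\quad\text{with equality if }w\in H_t .
\end{equation}

We turn to the real equation. Its solutions are monotone and do not cross each other. For $s\le t$, let $J(s,t)$ be the set of $x$ such that no solution defined on all of $[s,t]$ passes through $(t,x)$. This is a compact interval containing $\xi(t)$, and
\begin{equation}\label{eq:J}
4\sqrt{t-s}\le|J(s,t)|\le8\rho(s,t).
\end{equation}
Indeed, the distance $\ell$ between two solutions on opposite sides of the graph satisfies $\dot\ell\ge8/\ell$. The solutions started from $\xi(s)\pm2\rho(s,t)$ have speed at most $2/\rho(s,t)$ until time $t$.

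Off the graph of $\xi$, a first integral is locally the composition of a continuous function with the flow of \eqref{eq:real}. So it is a continuous weak solution of $\partial_tu+\frac2{x-\xi}\partial_xu=0$ there.

\subsection{Outline}

In Section~\ref{se:sources} we find the equation that a first integral satisfies on the graph itself. If the quadratic oscillation is finite, the graph can only carry a point source, whose strength is $A'$ (Proposition~\ref{pr:source}). The Cauchy transform turns the resulting equation into Loewner's partial differential equation. This gives the equivalence of \ref{it:trace} and \ref{it:mass}.

In Section~\ref{se:capacity} we use Hadamard's formula to compare $\capa$ with logarithmic capacity in the plane. This proves Theorem~\ref{th:general}, and with it the rest of Theorem~\ref{th:main}. Section~\ref{se:simple} contains the proofs of the results on simple traces.

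\section{Sources of first integrals}
\label{se:sources}

The main goal of this section is the following statement. It is the only place where quadratic oscillation enters.

\begin{proposition}\label{pr:source}
Suppose $\xi$ has finite quadratic oscillation. Let $u$ be a compactly supported first integral whose mass $A$ is absolutely continuous. Then \eqref{eq:source} holds with $h=A'$ for every $\varphi\in C^\infty(\RR;\CC)$.
\end{proposition}

\begin{proof}
Let $N(t)$ be the left-hand side of \eqref{eq:source} minus the right-hand side. Constants may depend on $\xi$, $\varphi$ and $\|u\|_\infty$.

We first estimate the increment of $N$ over an interval $[a,b]$. Let $\rho=\rho(a,b)$, $c=\xi(a)$ and $\psi=\varphi-\varphi(c)$. Then
\[ N(b)-N(a)=\int_\RR(u_b-u_a)\psi\,dx-\int_a^b\!\int_\RR u_r\,\cL_r\psi\,dx\,dr-\int_a^b\psi(\xi(r))A'(r)\,dr . \]
Let $\chi(x)=\chi_0((x-c)/\rho)$, where $\chi_0$ is a fixed smooth function that equals $1$ on $[-2,2]$ and vanishes outside $[-3,3]$. Since $\psi(1-\chi)$ vanishes near $\xi[a,b]$, the transport equation gives
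\[ \int_\RR(u_b-u_a)\psi(1-\chi)\,dx=\int_a^b\!\int_\RR u_r\,\partial_x\frac{2\psi(1-\chi)}{x-\xi(r)}\,dx\,dr . \]
Therefore
\begin{equation}\label{eq:increment}
N(b)-N(a)=\int_\RR(u_b-u_a)\psi\chi\,dx-\int_a^b\!\int_\RR u_r\,\cL_r(\psi\chi)\,dx\,dr-\int_a^b\psi(\xi(r))A'(r)\,dr .
\end{equation}
We have $|\psi\chi|\lesssim\rho$ and $|(\psi\chi)''|\lesssim1/\rho$. For $|x-c|\ge3\rho$ we have $\cL_r(\psi\chi)(x)=2\psi(\xi(r))/(x-\xi(r))^2$. It follows that
\[ |\cL_r(\psi\chi)(x)|\lesssim\frac{\rho}{\rho^2+(x-c)^2},\qquad \int_\RR\cL_r(\psi\chi)\,dx=0 . \]
Thus $|N(b)-N(a)|\lesssim\rho^2+\rho\int_a^b|A'|$, and $N$ is continuous. Moreover, the right-hand side of \eqref{eq:increment} does not change when a constant is subtracted from $u$. So if $u$ is within $\varepsilon$ of a constant on $[a,b]\times[c-\eta,c+\eta]$, where $\eta\ge3\rho$, then
\begin{equation}\label{eq:local}
|N(b)-N(a)|\lesssim\Big(\varepsilon+\frac\rho\eta\Big)\rho^2+\rho\int_a^b|A'|\,dr .
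\end{equation}

Now we sum these estimates. The measures $\sum_{[a,b]\in\pi_n}\rho(a,b)^2\delta_a$ have bounded total mass, so we may assume that they converge weakly to a finite measure $\nu$. Fix $\varepsilon>0$ and $t<T$. By \ref{it:right} there is $\eta>0$ such that $u$ is within $\varepsilon$ of $u(t,\xi(t))$ on $[t,t+\eta]\times[\xi(t)-2\eta,\xi(t)+2\eta]$. Let $t'\in{]t,t+\eta]}$ satisfy $\osc_{[t,t']}\xi\le\eta$, and let $[s,s']\subseteq{]t,t'[}$. Cut $[s,s']$ at the points of $\pi_n$, apply \eqref{eq:local} to each piece, and let $n\to\infty$. This gives $|N(s')-N(s)|\le C\varepsilon\,\nu([s,s'])$, with $C$ independent of $t$ and $\varepsilon$. By continuity,
\[ |N(t')-N(t)|\le C\varepsilon\,\nu({]t,t'[}) . \]

Consider the set of $t$ with $|N(t)|\le C\varepsilon\,\nu({[0,t[})$. It contains $0$, it is closed under increasing limits, and it contains a right neighbourhood of each of its points $t<T$. So it equals $[0,T]$. Since $\varepsilon$ was arbitrary, $N=0$.
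\end{proof}

Next we pass to the Cauchy transform $C_t(w)=\int_\RR\frac{u_t(x)}{x-w}\,dx$. For $\varphi(x)=1/(x-w)$ we have
\begin{equation}\label{eq:quotient}
\frac{\varphi(x)-\varphi(\xi(r))}{x-\xi(r)}=\frac1{(w-\xi(r))(x-w)},
\end{equation}
so that \eqref{eq:source} reads
\begin{equation}\label{eq:cauchy}
C_t(w)=C_0(w)-\int_0^t\frac{2C_r'(w)+h(r)}{w-\xi(r)}\,dr .
\end{equation}

\begin{lemma}\label{le:hadamard}
Let $\xi$ be continuous, let $u$ be a real, compactly supported first integral, and let $v_t$ be the Poisson extension of $u_t$ to $\HH$. Then a real function $h\in L^1$ is the source of $u$ if and only if
\begin{equation}\label{eq:hadamard}
v_t(g_t(z))=v_0(z)+\frac1\pi\int_0^tP_r(z)h(r)\,dr\qquad\text{for all }t\text{ and }z\in H_t .
\end{equation}
\end{lemma}

\begin{proof}
Expand $1/(x-w)$ in powers of $x$. We see that \eqref{eq:source} holds for all polynomials if and only if \eqref{eq:cauchy} holds for large $|w|$, or equivalently for all $w\in\HH$. The characteristics of \eqref{eq:cauchy} are the paths $t\mapsto g_t(z)$. By the chain rule, \eqref{eq:cauchy} is therefore equivalent to
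\[ C_t(g_t(z))=C_0(z)-\int_0^t\frac{h(r)}{g_r(z)-\xi(r)}\,dr,\qquad z\in H_t . \]
Both sides are holomorphic in $H_t$ and vanish at $\infty$, so they agree if and only if their imaginary parts do. Since $\Im C_t=\pi v_t$, this is \eqref{eq:hadamard}.
\end{proof}

\begin{proof}[Proof that \ref{it:trace} and \ref{it:mass} are equivalent]
Suppose the trace exists, and let $F(t,x)=f_t(x)$. If $x(\cdot)$ is a solution on $[s,t]$, then $f_{s,t}(x(t)+iy)\to x(s)$ as $y\searrow0$, so $f_t(x(t))=f_s(x(s))$. Property \ref{it:right} follows from $f_{t'}=f_t\circ f_{t,t'}$, \eqref{eq:close} and the continuity of $f_t$ on $\barH$. Property \ref{it:tip} is the continuity of $\gamma$. So $F$ is a first integral; this holds for any continuous $\xi$ that generates a trace. By Cauchy's theorem and the expansion of $f_t$ at $\infty$, we have $\int_{-R}^Rf_t\,dx\to2\pi it$.

Conversely, let $F$ be as in \ref{it:mass}. We split off its tails. Choose $R$ so large that solutions started at time $0$ from $|x|\ge R$ never reach the graph. Let $\theta_0\in C_c^\infty(\RR)$ equal $1$ on $[-R-1,R+1]$. Transport $\theta_0$ along these solutions and extend it by $1$ in between. This defines a continuous first integral $\theta$. Write
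\[ F-x=u+\tilde u,\qquad u=\theta F,\qquad \tilde u=(1-\theta)F-x . \]
Where $\theta\ne1$ we have $F(t,x)=f_t(x)$. Hence $\tilde u$ is $C^1$, and $\partial_t\tilde u=-2(\partial_x\tilde u+1)/(x-\xi)$, where both sides vanish near the graph. At infinity, $\tilde u=-2t/x+O(x^{-2})$ and $\partial_x\tilde u=O(x^{-2})$. So $\tilde A(t)=\pv\int\tilde u_t\,dx$ is $C^1$, and so is the mass $2\pi it-\tilde A(t)$ of $u$.

Let $w\in\CC\setminus\RR$ and $\varphi(x)=1/(x-w)$. Using \eqref{eq:quotient}, integration by parts, and $\pv\int\varphi\,dx=\pi i\operatorname{sgn}\Im w$, we get
\begin{align*}
\frac d{dt}\int_\RR\tilde u_t\varphi\,dx-\varphi(\xi(t))\tilde A'(t)
&=-2\pv\int_\RR\frac{\partial_x\tilde u_t+1}{(w-\xi(t))(x-w)}\,dx\\
&=\int_\RR\tilde u_t\,\cL_t\varphi\,dx-\frac{2\pi i\operatorname{sgn}\Im w}{w-\xi(t)} .
\end{align*}
We add the identity that Proposition~\ref{pr:source} gives for $u$. The result is that the Cauchy transform $C_t$ of $F(t,x)-x$ satisfies
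\[ \partial_tC_t(w)=-\frac{2C_t'(w)+2\pi i(1+\operatorname{sgn}\Im w)}{w-\xi(t)},\qquad C_0=0 . \]
In the lower half-plane, $C_t$ is constant along the paths $\overline{g_t(z)}$, so it vanishes. In $\HH$, the function $w+C_t(w)/(2\pi i)$ is constant along the paths $g_t(z)$, so it equals $f_t(w)$. The Poisson integral of $F(t,x)-x$ is therefore
\[ \frac{C_t(w)-C_t(\bar w)}{2\pi i}=f_t(w)-w . \]
Since $F(t,x)-x$ is bounded and continuous in $x$, the map $f_t$ extends continuously to $\barH$ with boundary values $F(t,\cdot)$. In particular $F$ is unique. Finally, $f_t(\xi(t))$ is continuous in $t$ by \ref{it:tip}, so it is the trace.
\end{proof}

\section{Proof of \ref{it:wiener} in Theorem~\ref{th:main}}
\label{se:capacity}

By Proposition~\ref{pr:source}, property \ref{it:wiener} says that $\capa(\{t\})=0$ for all $t>0$. So it remains to prove Theorem~\ref{th:general}, which is the combination of Propositions~\ref{pr:upper} and~\ref{pr:lower} below. In this section $\xi$ is any continuous function, and constants depend only on $T$ and $\|\xi\|_\infty$.

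\begin{proposition}\label{pr:upper}
If $\xi$ generates a continuous trace, then the upper bound in \eqref{eq:capdiam} holds. In particular, $\capa(\{t\})=0$ for every $t>0$.
\end{proposition}

\begin{proof}
Let $V\in C_c^\infty(\CC;\RR)$. Then $u(t,x)=V(f_t(x))$ is a compactly supported first integral. To find its source, let $q=-\Delta V/(2\pi)$ and consider
\[ V_t(w)=V(w)-\int_\HH G_t(z,w)q(z)\,dz,\qquad w\in H_t, \]
where $dz$ denotes area. This function is bounded and harmonic. When $g_t(w)$ tends to a real point, the integral tends to $0$, because $G_t(z,w)\to0$ for each $z$ and the bound $G_t\le G$ gives uniform integrability. Hence $V_t=v_t\circ g_t$. By \eqref{eq:green}, identity \eqref{eq:hadamard} holds with
\[ h(r)=4\pi\int_\HH P_r(z)q(z)\,dz . \]
So $h$ is the source of $u$. Using \eqref{eq:green} once more,
\begin{equation}\label{eq:hbound}
\int_0^Th^2\,dr\le4\pi^2\int_\HH\int_\HH G(z,w)|q(z)||q(w)|\,dz\,dw .
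\end{equation}

We now choose $V$. Let $d=\diam\gamma(I)$ and $z_0\in\gamma(I)$. Let $p\lesssim d^{-2}$ be a smooth probability density that is radially symmetric about $z_0$ and supported in $\{d\le|z-z_0|\le2d\}$. Put
\[ \Lambda(z)=\int_\CC\log\frac{4\diam\gamma[0,T]+2}{|z-w|}\,p(w)\,dw . \]
On the disc $|z-z_0|\le d$, the function $\Lambda$ equals a constant $\ell$ comparable to $\log(2+1/d)$. Also $|\nabla\Lambda(z)|\le1/\max(|z-z_0|,d)$. Let $\chi\in C_c^\infty(\CC)$ equal $1$ within distance $1$ of the trace, and set $V=\chi\Lambda/\ell$.

Then $u(t,\xi(t))=V(\gamma(t))=1$ for $t\in I$. We have $|q|\lesssim(p+1)/\ell$ on the support of $\chi$, so \eqref{eq:hbound} gives $\int h^2\lesssim1/\ell$. The Sobolev trace inequality gives $\|u_0\|^2_{H^{1/2}}\lesssim\|V\|^2_{H^1(\CC)}\lesssim1/\ell$. Hence $\capa(I)\lesssim1/\ell$.
\end{proof}

\begin{remark}\label{re:interior}
Suppose $\gamma(t)\in\HH$. Take $I=[t-\delta,t]$, $z_0=\gamma(t)$, and a fixed cutoff $\chi$ that is supported in $\HH$ and equals $1$ near $\gamma(t)$. As $\delta\to0$, we obtain functions $V\in C_c^\infty(\HH)$ that equal $1$ near $\gamma(t)$ and for which $\int_0^Th^2\to0$.
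\end{remark}

For the converse we need a lower bound on the energy. We write $|\cdot|$ for Lebesgue measure on $\RR$.

\begin{lemma}\label{le:projection}
Let $u$ be a real, compactly supported first integral with source $h$, and suppose $E=\|u_0\|^2_{H^{1/2}}+\int_0^bh^2$ is finite. Let $O$ be a non-empty open set such that each $z\in O$ satisfies $|g_t(z)-\xi(t)|<1$ and $v_t(g_t(z))>1/2$ for some $t\le b$ with $z\in H_t$. Then
\[ E\,\log(2+1/\lambda)\gtrsim1,\qquad\text{where }\lambda=\max(|\Re O|,|\Im O|). \]
\end{lemma}

\begin{proof}
By \eqref{eq:close}, $O$ lies in a fixed disc. Suppose that $\lambda=|\Re O|$; the other case is the same. Choose a compact set $S\subseteq\Re O$ with $|S|\ge\lambda/2$, and a step function $y$ with $x+iy(x)\in O$ for $x\in S$. Let $m$ be the image of normalised Lebesgue measure on $S$ under $x\mapsto x+iy(x)$. Then
\[ W:=\iint\Big(1+\log^+\frac1{|z-w|}\Big)\,dm(z)\,dm(w)\lesssim\log(2+1/\lambda). \]
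By Lemma~\ref{le:hadamard},
\[ \frac12\le\int v_0\,dm+\frac1\pi\int_0^b|h(r)|\int P_r\,dm\,dr . \]
By \eqref{eq:green} we have $\int_0^b(\int P_r\,dm)^2\,dr\le\frac14\iint G\,dm\,dm\lesssim W$. So the second term is $\lesssim\sqrt{EW}$.

For the first term, write $v_0(x+iy)=\frac1{2\pi}\int e^{i\omega x-|\omega|y}\hat u_0(\omega)\,d\omega$. The Cauchy--Schwarz inequality gives
\[ \Big|\int v_0\,dm\Big|^2\lesssim\|u_0\|_{H^{1/2}}^2\iint\Big|\int_0^\infty\frac{e^{i\omega(z-\bar w)}}{1+\omega}\,d\omega\Big|\,dm(z)\,dm(w). \]
Splitting at $\omega=1/|z-\bar w|$ and integrating by parts, we bound the inner integral by a constant times $1+\log^+(1/|z-\bar w|)$. Since $|z-\bar w|\ge|z-w|$, the first term is also $\lesssim\sqrt{EW}$.
\end{proof}

\begin{proposition}\label{pr:lower}
If $\capa(\{t\})=0$ for every $t>0$, then $\xi$ generates a continuous trace, and the lower bound in \eqref{eq:capdiam} holds.
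\end{proposition}

\begin{proof}
Let $u$ be as in the definition of $\capa$, with finite energy, and suppose $u(t,\xi(t))\ge1$. Since $u_t$ is continuous, $v_t>1/2$ on a half-disc around $\xi(t)$ of radius less than $1$. Call its image under $f_t$ the set $N_t$. It is open and connected.

\emph{Step 1: the tip exists.} Let $t>0$, and apply Lemma~\ref{le:projection} to $O=N_t$. Since $\capa(\{t\})=0$, we can choose $u$ so that $\diam N_t$ is arbitrarily small. Hence
\begin{equation}\label{eq:tip}
\gamma(t):=\lim_{\HH\ni w\to\xi(t)}f_t(w)
\end{equation}
exists. For $t=0$ this is trivial. By \eqref{eq:tip}, \eqref{eq:close} and $f_{t'}=f_t\circ f_{t,t'}$, the function $\gamma$ is right-continuous.

\emph{Step 2: for $t>0$, the point $\gamma(t)$ is a limit point of $\gamma(s)$ as $s\nearrow t$.} Let $\delta\in{]0,t[}$. By \eqref{eq:J} there is $x\in J(t-\delta,t)$ with $x\ne\xi(t)$. Followed backwards, the solution $x(\cdot)$ through $(t,x)$ reaches the graph at some time $s\in{[t-\delta,t[}$. For $s'\in{]s,t[}$ we have $f_{s',t}(x+iy)\to x(s')$ as $y\searrow0$. By \eqref{eq:close},
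\[ \limsup_{y\searrow0}|f_{s,t}(x+iy)-\xi(s)|\le|x(s')-\xi(s)|+C\rho(s,s'), \]
and the right-hand side tends to $0$ as $s'\searrow s$. So $f_t(x+iy)\to\gamma(s)$. Since $|x-\xi(t)|\le8\rho(t-\delta,t)$, it follows from \eqref{eq:tip} that $\gamma(s)\to\gamma(t)$ as $\delta\to0$.

Consequently $\Re\gamma$ and $\Im\gamma$ have the intermediate value property. For instance, let $a<b$ and $\Re\gamma(a)<c<\Re\gamma(b)$, and put $t=\inf\{r\ge a\mid\Re\gamma(r)\ge c\}$. Right-continuity gives $t>a$ and $\Re\gamma(t)\ge c$, and the statement just proved gives $\Re\gamma(t)\le c$.

\emph{Step 3: the diameter bound.} Let $u$ be as in the definition of $\capa(I)$, with energy $E<\infty$, and let $O=\bigcup_{t\in I}N_t$. For $t\in I$, the number $\Re\gamma(t)$ lies in the closure of the interval $\Re N_t\subseteq\Re O$. So it belongs to $\Re O$, or it is an endpoint of one of the countably many components of $\Re O$. By Step 2, the set $\Re\gamma(I)$ is an interval, and its length is therefore at most $|\Re O|$. The same holds for the imaginary part. Lemma~\ref{le:projection} now gives
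\begin{equation}\label{eq:diam}
E\,\log\big(2+1/\diam\gamma(I)\big)\gtrsim1
\end{equation}
unless $\diam\gamma(I)=0$.

Finally, let $t>0$ and take $u$ of small energy with $u(t,\xi(t))\ge1$. By \ref{it:tip}, we have $2u(r,\xi(r))\ge1$ for all $r$ in a neighbourhood $I$ of $t$ in $[0,T]$. Since $h\in L^2[0,T]$, the energy of $2u$ up to the end of $I$ is small if $I$ is short. By \eqref{eq:diam}, $\gamma$ is continuous at $t$. So $\gamma$ is a continuous trace, and \eqref{eq:diam} is the asserted bound.
\end{proof}

\section{More on simple traces}
\label{se:simple}

In this section we prove Corollaries~\ref{co:simple} and~\ref{co:alternative} and Theorems~\ref{th:test} and~\ref{th:brownian}. The first lemma is essentially known, cf.\ \cite{Lin05}.

\begin{lemma}\label{le:collisions}
A continuous trace is simple if and only if its driving function has no collisions.
\end{lemma}

\begin{proof}
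If $\gamma$ is simple, the closure of the hull $g_s(\gamma{]s,T]})$ meets $\RR$ only in $\xi(s)$. So no other real point is swallowed after time $s$.

Conversely, suppose there are no collisions, and let $s<t$. Choose $r\in{]s,t[}$ with $\gamma(r)\ne\gamma(t)$, and let $w$ be a limit point of $f_{r,t}(\xi(t)+iy)$ as $y\searrow0$. Then $f_r(w)=\gamma(t)$, so $w\ne\xi(r)$. If $w$ were real, the solution from $(r,w)$ would exist up to time $t$. By continuous dependence on the initial point its value at $t$ would be $\xi(t)$, which is absurd. Hence $w\in\HH$ and $\gamma(t)\in H_r\subseteq\HH\setminus\gamma[0,s]$.
\end{proof}

For the rest of the paper, the notation $x^\pm,L,Q$ refers to a function $\xi$ without collisions. Let us check that it is well defined. The solutions started from $(s,\xi(s)+\varepsilon)$ decrease, as $\varepsilon\searrow0$, to a function $x^+(s,\cdot)$. By monotone convergence, $x^+(s,t)=\xi(s)+\int_s^t2/X^+(s,r)\,dr$, so $X^+(s,r)>0$ for almost every $r>s$. After such a time $r$, the function $x^+(s,\cdot)$ is a solution and cannot reach the graph. So it is a solution on $]s,T]$. The same holds for $x^-$, and $J(s,t)=[x^-(s,t),x^+(s,t)]$.

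Let $\tau(t,x)=\max\{s\mid x\in J(s,t)\}$, and $\tau(t,x)=0$ if $x\notin J(0,t)$. For $s<s'\le t$, the interval $J(s',t)$ lies in the interior of $J(s,t)$. Hence the sets $\{\tau\ge s\}$ are closed and the sets $\{\tau>s\}$ are open, so $\tau$ is continuous. It follows that the first integrals with $u_0=0$ are exactly the functions $U\circ\tau$ with $U$ continuous and $U(0)=0$. Since $|J(s,t)|=L(s,t)$, the mass of $U\circ\tau$ is $A_U$.

\subsection{Proof of Corollary~\ref{co:simple}}

By Lemma~\ref{le:collisions} we may assume that there are no collisions. The first integrals with $F(0,x)=x$ are the functions that equal $g_t^{-1}$ outside $J(0,t)$ and $\Gamma\circ\tau$ on $J(0,t)$, where $\Gamma$ is continuous and $\Gamma(0)=0$. Since $g_t(x)-x=O(1/|x|)$ at infinity, the formula for the integral of an inverse function gives
\[ \lim_{R\to\infty}\int_{[-R,R]\setminus J(0,t)}g_t^{-1}(x)\,dx=-\pv\int_\RR(g_t(x)-x)\,dx . \]
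So \eqref{eq:abel} is property \ref{it:mass} of Theorem~\ref{th:main}.

The condition in the second part of the corollary implies \ref{it:wiener}. Conversely, it holds for a simple trace by Remark~\ref{re:interior}, with $U=V\circ\gamma$.\qed

\subsection{Proof of Theorem~\ref{th:test} and Corollary~\ref{co:alternative}}

For Lipschitz test functions no assumption on the quadratic oscillation is needed.

\begin{lemma}\label{le:lipschitz}
If $U$ is real and Lipschitz with $U(0)=0$, then $U\circ\tau$ has the source $h_U(r)=\int_0^rQ(s,r)U'(s)\,ds$.
\end{lemma}

\begin{proof}
We have $u_t=\int_0^tU'(s)\mathbf 1_{J(s,t)}\,ds$. The harmonic measure of $J(s,t)$ seen from $g_t(z)$ is
\[ \frac1\pi\arg\frac{g_t(z)-x^+(s,t)}{g_t(z)-x^-(s,t)} . \]
It vanishes at $t=s$, and by the Loewner equation its derivative in $t$ is $P_t(z)Q(s,t)/\pi$. Fubini's theorem gives \eqref{eq:hadamard} with $h=h_U$.
\end{proof}

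\begin{proof}[Proof of Theorem~\ref{th:test}]
Fix $t>0$. Let $U_\delta$ be $0$ before $t-2\delta$, $1$ after $t-\delta$, and linear in between. Then $h_{U_\delta}\in L^2[0,T]$ by assumption, and $\int_0^th_{U_\delta}^2=e(t,\delta)$. Along some sequence $\delta\to0$, these functions are bounded in $L^2[0,t]$. They vanish on $[0,t-2\delta]$, so they tend weakly to $0$. By Mazur's lemma, there are convex combinations $U$ of the $U_\delta$ for which $\int_0^th_U^2$ is arbitrarily small. Since $U(t)=1$, we get $\capa(\{t\})=0$. Theorem~\ref{th:general} and Lemma~\ref{le:collisions} show that $\xi$ generates a simple trace.

Now let $\tilde\xi=\xi\circ\sigma$, and mark its associated objects with a tilde. If $x$ is a solution above the graph of $\xi$, then $(x\circ\sigma)'\le2/(x\circ\sigma-\tilde\xi)$. By comparison, the solution for $\tilde\xi$ with the same starting point stays above $x\circ\sigma$. The situation below the graph is symmetric. Hence $\tilde\xi$ has no collisions, and $\tilde Q(s,r)\le Q(\sigma(s),\sigma(r))$. The functions $U$ found above are non-decreasing, so $0\le\tilde h_{U\circ\sigma}\le h_U\circ\sigma$ and
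\[ \int_0^t\tilde h_{U\circ\sigma}^2\,dr\le\frac1c\int_0^{\sigma(t)}h_U^2\,dr\qquad\text{for all }t\le T' . \]
Thus every positive time has zero capacity for $\tilde\xi$ as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:alternative}]
Again we may assume that there are no collisions. We claim that $Q(s,r)\lesssim(r-s)^{-1/2}$ for $s$ in a compact subset of $[0,T[$ and all $r>s$. Comparison with a constant driving function gives $X^\pm(s,r)\ge2\sqrt{r-s}-2\osc_{[s,r]}\xi$, which proves the claim for $r-s\le\eta$ with $\eta$ small. For $r-s\ge\eta$, use $X^\pm(s,r)\ge X^\pm(s',r)$, where $s'\in[s,s+\eta/2]$ is taken from a finite set, and the fact that $X^\pm(s',\cdot)$ is continuous and positive on $]s',T]$.

By the claim and the previous proof, $\capa(\{t\})=0$ for $0<t<T$. Let $\mathcal U$ be the space of real Lipschitz functions that vanish at $0$ and are constant near $T$. The claim also shows that $h_U\in L^2[0,T]$ for $U\in\mathcal U$. Put
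\[ m=\inf\{\|h_U\|_{L^2[0,T]}\mid U\in\mathcal U,\ U(T)=1\}. \]
If $m=0$, then $\xi$ generates a simple trace by Theorem~\ref{th:general} and Lemma~\ref{le:collisions}. Conversely, suppose that $\xi$ generates a simple trace $\gamma$. For a driving function with square integrable derivative, $t\mapsto\gamma(t^2)$ is Lipschitz \cite[Theorem 2]{FS17}. So $\gamma$ is locally Lipschitz on $]0,T[$. The functions $V\circ\gamma$ from Remark~\ref{re:interior} (with $t=T$) then belong to $\mathcal U$, and $m=0$.

By the Hahn--Banach theorem, $m>0$ if and only if some $k\in L^2$ satisfies $\int_0^Tkh_U\,dr=U(T)$ for all $U\in\mathcal U$. By Fubini's theorem this is \eqref{eq:adjoint}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:brownian}}

Let $\xi=\sqrt\kappa B$, extended to a two-sided Brownian motion, and let $d=1+4/\kappa>2$. For a solution $x$ started at a fixed time and at a fixed distance from the graph, $|x-\xi|/\sqrt\kappa$ is a Bessel process of dimension $d$. It does not hit $0$. Taking rational times and distances, and recalling that solutions do not cross, we see that almost surely there are no collisions.

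For fixed $s$, the processes $X^\pm(s,\cdot)/\sqrt\kappa$ are Bessel processes started from $0$. Hence
\begin{equation}\label{eq:bessel}
\mathbb P\big(X^\pm(s,r)\le y\sqrt{r-s}\big)\lesssim y^d .
\end{equation}
Since $d>2$, this gives $\mathbb E\,Q(s,r)^2\lesssim(r-s)^{-1}$. By Minkowski's inequality, $\int_0^T(\int_0^rQ\,ds)^2\,dr$ has finite expectation.

It remains to find good scales at every time. Choose $\varepsilon\in{]0,1[}$ with $(1-\varepsilon)^2d>2$. Let $\lambda\ge2$ and $K$ be large constants, and put $M=\lambda^\varepsilon$ and $r_k=\lambda^{-k}$. Fix a time $b$, and write $t_k=b-r_k^2$ and $s_k=b-r_{k-1}^2/2$. We call $k$ \emph{good} for $b$ if
\begin{enumerate}[label=(\arabic*)]
\item\label{it:g1} $X^\pm(s_k,t_k)\ge2Mr_k$ for both signs,
\item\label{it:g2} $\int_{t_{k-1}}^{t_k}\big(r_{k-1}^{-2}\int_{t_{k-1}}^rQ(s,r)\,ds\big)^2\,dr\le K$,
\item\label{it:g3} $\osc_{[t_k,b]}\xi\le Mr_k$.
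\end{enumerate}
Suppose $k$ is good and $t\in[t_k,b]$. Let $\delta=(t-t_{k-1})/2$, so that $\delta\ge r_{k-1}^2/4$ and $t-\delta\le s_k$. For $s\le s_k$ and $r\in[t_k,t]$, conditions \ref{it:g1} and \ref{it:g3} and the monotonicity of $x^\pm$ give $X^\pm(s,r)\ge Mr_k$, and so $Q(s,r)\le4/r_k$. Together with \ref{it:g2} this yields
\begin{equation}\label{eq:good}
e(t,\delta)\le16K+16 .
\end{equation}

Conditions \ref{it:g1} and \ref{it:g2} depend only on the increments of $\xi$ in $[t_{k-1},t_k]$, so they are independent for different $k$. By \eqref{eq:bessel} and scaling, the probability that one of them fails is at most $C\lambda^{-(1-\varepsilon)d}$, provided $K$ is large depending on $\lambda$. Here $C$ depends only on $\kappa$.

For \ref{it:g3}, fix $n$ and let $O_k=r_k^{-1}\osc_{[t_k,b]}\xi$. Let $Y_k=r_k^{-1}\osc_{[t_k,t_{k+1}]}\xi$ for $k<n$, and $Y_n=O_n$. Then $O_k\le\sum_{j=k}^n\lambda^{k-j}Y_j$, so $\sum_{k=1}^nO_k^2\le4\sum_{k=1}^nY_k^2$. The $Y_k$ are independent, and $\mathbb E\,e^{cY_k^2}\le2$ for some $c=c(\kappa)>0$. So the probability that \ref{it:g3} fails for more than $\varepsilon n$ indices $k\in\{1,\dots,n\}$ is at most $2^n\exp(-c\varepsilon nM^2/4)$.

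Fix $N\ge1$. For large $n$, the probability that no $k\in\{N+1,\dots,n\}$ is good for $b$ is therefore at most
\[ 2^n\exp(-c\varepsilon n\lambda^{2\varepsilon}/4)+2^n\big(C\lambda^{-(1-\varepsilon)d}\big)^{(1-\varepsilon)n-N}. \]
If $\lambda$ is large enough, independently of $N$, this is $o(\lambda^{-2n})$ as $n\to\infty$. Take a union bound over the $O(\lambda^{2n})$ times $b\in r_n^2\mathbb Z\cap[0,T+1]$. Every $t\in[0,T]$ lies in $[b-r_n^2,b]$ for one of them. Letting $n\to\infty$, we find that almost surely every $t\in[0,T]$ satisfies \eqref{eq:good} for some $\delta\le r_N^2$. Since $N$ was arbitrary, $\liminf_{\delta\searrow0}e(t,\delta)\le16K+16$ for all $t$.

For the last assertion, apply Theorem~\ref{th:test} to $t\mapsto B(\kappa t)$, which has the law of $\sqrt\kappa B$, for all rational $\kappa\in{]0,4[}$ and integer $T$, with the time change $\sigma/\kappa$.\qed

\end{document}
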